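# Perron–Frobenius Data and Positive Powers

Claude

*Autonomous unpublished manuscript*

### Real and Hermitian polynomials in several variables

**Abstract.** Let $p$ be a real Laurent polynomial in $d$ variables. We give necessary and sufficient conditions for all large powers of $p$ to have nonnegative coefficients, with no restriction on its Newton polytope or its support. The conditions are finitely many inequalities attached to the faces of the polytope, and an algorithm decides them. They hold precisely when $p$ is the Perron–Frobenius eigenvalue of a companion matrix whose entries have nonnegative coefficients. We also determine all Hermitian polynomials some power of which is a sum of Hermitian squares. A dimension group is used to extend the positivity theorem to polynomial matrices.

## Preface

Part 1 (Chapters 1–2) concerns Hermitian forms on singular varieties. Part 2 (Chapters 3–6) concerns real polynomials and matrices, and uses only Theorem 1.3 from Part 1. A reader who accepts that theorem may begin with Chapter 3.

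## Introduction

We first recall the problem, then state its solution, and finally describe the chapters.

### 1. Background and motivation

A polynomial with some negative coefficients may have powers with none. Which polynomials behave in this way? The question arises for product type actions on AF-algebras, and for Markov chains, whose invariants are eigenvalues of polynomial matrices [DA94].

Handelman [Han92] showed that if one power of $p$ has nonnegative coefficients and $p(1,\dots,1)>0$, then so do all large powers. In one variable, De Angelis [DA03] characterized the case where all coefficients become strictly positive. Michelen and Sahasrabudhe [MS20] then solved the general one-variable problem, proving a conjecture of Bergweiler, Eremenko and Sokal.

In several variables, Tan and To [TT18, TT19] treated the case where the Newton polytope is smooth and every lattice point of its large dilates is to receive a positive coefficient. To our knowledge the general problem has remained open. Theorem A solves it.

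There is a Hermitian version of the question, studied by D'Angelo and Varolin [DV04, DAn11]: which real-valued polynomials on $\mathbb C^n$ have a power of the form $\sum|h_j|^2$, with the $h_j$ holomorphic? Catlin and D'Angelo [CD99] gave a sufficient condition. Theorem 2.1 gives a necessary and sufficient one.

Condition 3 of Theorem A draws on the analysis by Bratteli, Jorgensen and Ostrovs'kyĭ [BJO04, Chapters 5, 7 and 14] of the matrices

$$J=\begin{pmatrix}m_1&1&&\\ m_2&0&\ddots&\\ \vdots&&\ddots&1\\ m_n&0&\cdots&0\end{pmatrix}.\tag{0.1}$$

They present the dimension group of $J$ as a quotient of a polynomial ring, and split the defining polynomial into its Perron factor and a cofactor. The order is read from the left Perron–Frobenius eigenvector $\alpha$. Finer information comes from its pairing $\langle\alpha|v\rangle$ with the right eigenvector, which is a derivative of the defining polynomial.

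We let the entries of $J$ depend on $x$. The pairing then transfers positivity from the $m_j$ to the first-order terms of the eigenvalue along each face (Chapter 5). A similar description of the order by eigenvectors lets us pass from a matrix with arbitrary signs to one with positive Perron data (Chapter 4).

The analytic input is the theorem of [CD99]. The idea of applying it to $p(x\bar x')$ is due to Tan and To. Their smoothness hypothesis is removed by extending that theorem to singular varieties.

### 2. Three ways of measuring positivity

Write $w=(x,z)\in(\mathbb C^*)^{d+1}$. The letter $u$ always denotes such a point with positive coordinates. Let $S\subset\mathbb Z^d\times\{1\}$ be finite and nonempty, with convex hull $\Delta$, and put $NS=S+\dots+S$ ($N$ terms). Let $\mathcal A_N$ be the space of real Laurent polynomials supported in $NS$. An element of $\mathcal A_N$ is *full* if its coefficient at every point of $NS$ is positive.

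Let $F$ be a face of $\Delta$; faces are nonempty and include $\Delta$. We use the following notation.

* $S_F=S\cap F$, and $\Gamma_F\subset\mathbb Z^{d+1}$ is the group generated by $S_F$.
* $\mathcal N_F\subset\mathbb Z^{d+1}/\Gamma_F$ is the monoid generated by the classes of the points of $S$.
* $\omega_F$ is a linear functional which is zero on $S_F$ and positive on $S\setminus S_F$.
* An *atom* is a nonzero element of $\mathcal N_F$ that is not a sum of two nonzero elements. Since $\omega_F>0$ on $\mathcal N_F\setminus\{0\}$, the atoms generate $\mathcal N_F$, and each is the class of a point of $S$.
* For a polynomial $f$ and a class $g$, $f_g$ is the sum of the terms of $f$ with exponent in $g$. For $f\in\mathcal A_1$ we write $f_F$ for $f_0$.
* The point $w$ is *aligned on $F$* if the numbers $w^s$, $s\in S_F$, all have the same argument.

**Theorem A.** *Let $0\ne p\in\mathbb R[x_1^{\pm1},\dots,x_d^{\pm1}]$, put $P=zp$, and let $S$ be the support of $P$. The following conditions are equivalent.*

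1. *Some power $p^N$, $N\ge1$, has nonnegative coefficients, and $p(1,\dots,1)>0$.*
2. *$P^N$ is full for all large $N$.*
3. *There are Laurent polynomials $m_1,\dots,m_n$ with nonnegative coefficients such that $p(x)$ is the spectral radius of the matrix (0.1) for every $x>0$.*
4. *For every face $F$:*
   * *(a) $P_F(u)>0$, and $P_g(u)>0$ for every atom $g$ of $\mathcal N_F$, at all $u>0$;*
   * *(b) $|P_F(w)|<P_F(|w|)$ whenever $w$ is not aligned on $F$.*

For $d=1$, condition 4 reduces to the strong positivity and covering conditions of [MS20].

### 3. Outline

Chapter 1 extends the Catlin–D'Angelo theorem to singular cones, and Chapter 2 deduces the Hermitian classification. Chapter 3 states a positivity theorem for matrices, whose scalar case is the implication 4 ⇒ 2, and establishes the estimates it needs. Its proof is completed in Chapter 4. Theorem A is proved in Chapter 5. Chapter 6 contains the decidability statements and an example.

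# Part 1. Hermitian Forms

## Chapter 1. Hermitian forms on a singular cone

Let $\mathcal P_m$ be the space of homogeneous polynomials of degree $m$ on $\mathbb C^k$. A *form of degree $m$* is a polynomial
$$R(y,y')=\sum_{|\mu|=|\nu|=m}r_{\mu\nu}\,y^\mu\,\overline{y'^\nu}$$
whose matrix $(r_{\mu\nu})$ is Hermitian. It is *definite* if this matrix is positive definite. For a linear functional $\phi$ on $\mathcal P_m$, put
$$R[\phi]=\sum r_{\mu\nu}\,\phi(y^\mu)\,\overline{\phi(y^\nu)}.$$

Let $Y\subset\mathbb C^k$ be a closed algebraic cone with ideal $I$. Its Zariski tangent space at $y$ is
$$T_yY=\{\eta:\partial_\eta f(y)=0\text{ for all }f\in I\}.$$

**Definition 1.1.** A form $R$ of degree $m\geq1$ is *strict on $Y$* if the following hold for all $y\in Y\setminus\{0\}$.

* (S1) $R(y,y)>0$.
* (S2) $|R(y,y')|^2<R(y,y)R(y',y')$ for $y'\in Y\setminus\mathbb Cy$.
* (S3) $\partial_\eta\bar\partial_\eta\log R(y,y)>0$ for $\eta\in T_yY\setminus\mathbb Cy$.

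Powers of a strict form are strict. Put $\delta_y(f)=f(y)$ and $\delta_{y,\eta}(f)=\partial_\eta f(y)$. The inequalities (S2) and (S3) say that two Gram determinants are positive. Hence $R$ is strict on $Y$ if and only if $R[\phi]>0$ for all nonzero functionals
$$\phi=a\delta_y+b\delta_{y'}\quad\text{or}\quad\phi=a\delta_y+b\delta_{y,\eta}\tag{1.1}$$
with $y,y'\in Y\setminus\{0\}$ and $\eta\in T_yY$.

We quote the following result; see also its formulation in [TT18]. For $Y=\mathbb C^k$, (S2) is the strong global Cauchy–Schwarz condition, and (S3) is strong pseudoconvexity of $\{R(y,y)<1\}$.

**Theorem 1.2** (Catlin–D'Angelo [CD99]). *Let $R$ be strict on $\mathbb C^k$, and let $Q$ be a form with $Q(y,y)>0$ for $y\ne0$. Then $QR^N$ is definite for all large $N$.*

We now come to the main result of this chapter.

**Theorem 1.3.** *Let $R$ be strict on $Y$, and let $Q$ be a form with $Q(y,y)>0$ on $Y\setminus\{0\}$. Then for all large $N$, $QR^N$ agrees on $Y\times Y$ with a definite form.*

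*Proof.* We may assume $k\ge2$. Let $I$ be generated by homogeneous polynomials of degree at most $e_0$, where $e_0\ge1$. For $e>e_0$ put
$$E_e(y,y')=\sum_f f(y)\overline{f(y')},$$
where $f$ runs over a basis of $I\cap\mathcal P_e$. This form vanishes on $Y\times Y$, and $E_e(y,y)>0$ off $Y$. Let $m$ be the degree of $R$, and fix $j$ with $e=jm>e_0$.

Let $\Sigma$ be the set of all functionals (1.1) on $\mathcal P_e$, where now $(y,y')$ and $(y,\eta)$ are arbitrary independent pairs in $\mathbb C^k$. Equivalently, $\phi\in\Sigma$ if there are a plane and a nonzero quadratic polynomial $q$, homogeneous on that plane, such that $\phi$ kills every polynomial whose restriction to the plane is divisible by $q$. The planes and the projective classes of such $q$ form a compact space. So $\Sigma$ is a closed cone.

We claim that
$$0\ne\phi\in\Sigma,\quad E_e[\phi]=0\quad\Longrightarrow\quad R^j[\phi]>0.\tag{1.2}$$
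The hypothesis says that $\phi$ kills $I\cap\mathcal P_e$. Let $f$ be a generator of $I$, of degree $t\le e_0$.

Suppose $\phi=a\delta_y+b\delta_{y'}$. Choose a linear $\ell$ with $\ell(y)=1$ and $\ell(y')=0$. Then $0=\phi(f\ell^{e-t})=af(y)$. So $y\in Y$ if $a\ne0$, and likewise $y'\in Y$ if $b\neq0$.

Suppose $\phi=a\delta_y+b\delta_{y,\eta}$ with $b\ne0$. Choose linear $\ell,\ell'$ dual to $y,\eta$. Then $0=\phi(f\ell'\ell^{e-t-1})=bf(y)$, and hence $0=\phi(f\ell^{e-t})=b\,\partial_\eta f(y)$. So $y\in Y$ and $\eta\in T_yY$.

In both cases (1.2) follows, because $R^j$ is strict on $Y$.

We now use the compactness argument of Finsler's lemma. On the unit sphere of $\Sigma$, the continuous function $E_e[\phi]$ is nonnegative, and $R^j[\phi]$ is positive at its zeros. Hence
$$\tilde R=R^j+CE_e$$
is positive on that sphere for large $C$. This means that $\tilde R$ is strict on $\mathbb C^k$.

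In the same way, for $j\le i<2j$, adding a large multiple of the appropriate $E_{e'}$ to $QR^i$ gives a form $\tilde Q_i$ which is positive on the diagonal away from $0$. By Theorem 1.2, $\tilde Q_i\tilde R^N$ is definite for all large $N$. It agrees with $QR^{i+jN}$ on $Y\times Y$, and the exponents $i+jN$ include all large integers. ∎

## Chapter 2. Complete classification in the Hermitian case

Let $r\ne0$ be a real-valued polynomial in $\xi,\bar\xi$, where $\xi\in\mathbb C^n$. Diagonalizing its coefficient matrix gives
$$r=\sum_{i=1}^k\varepsilon_i|g_i|^2,\qquad\varepsilon_i=\pm1,$$
with linearly independent holomorphic polynomials $g_i$. Put $\langle y,y'\rangle=\sum\varepsilon_iy_i\bar y'_i$. Let $Y_r\subset\mathbb C^k$ be the Zariski closure of $\{cg(\xi):c\in\mathbb C,\ \xi\in\mathbb C^n\}$. It is irreducible and spans $\mathbb C^k$.

A *squared norm* is a finite sum $\sum|h_j|^2$ with the $h_j$ holomorphic polynomials.

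**Theorem 2.1.** *The following conditions are equivalent.*

1. *Some power $r^N$, $N\ge1$, is a squared norm, and $r$ is positive somewhere.*
2. *All large powers of $r$ are squared norms.*
3. *The form $\langle\,,\rangle$ is positive definite on the span of any two points of $Y_r$, and on $T_yY_r$ for every $y\in Y_r\setminus\{0\}$.*

*Proof.* The implication 2 ⇒ 1 is clear. Condition 3 says that $\langle\,,\rangle$ is strict on $Y_r$, so 3 ⇒ 2 follows from Theorem 1.3.

Assume 1, and write $r^N=\sum|h_j|^2$ with the $h_j$ linearly independent. Polarization gives
$$\langle g(\xi),g(\xi')\rangle^N=\sum h_j(\xi)\overline{h_j(\xi')}.$$
Evaluating at finitely many $\xi'$ shows that $h_j=H_j\circ g$ for some $H_j\in\mathcal P_N$. By Zariski density,
$$\langle y,y'\rangle^N=\sum H_j(y)\overline{H_j(y')}\qquad(y,y'\in Y_r).\tag{2.1}$$

If $y\in Y_r$ and $\langle y,y\rangle=0$, then $H(y)=0$. So $y$ is orthogonal to $Y_r$, and $y=0$. Since $Y_r\setminus\{0\}$ is connected and $r$ is positive somewhere, (S1) holds.

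By (2.1) and the Cauchy–Schwarz inequality, (S2) can fail only if $H(y')=cH(y)$. Then $\langle y',\cdot\rangle^N=c\langle y,\cdot\rangle^N$ on $Y_r$. Irreducibility gives $\langle y',\cdot\rangle=c'\langle y,\cdot\rangle$ on $Y_r$, so $y'=c'y$.

Finally, let $0\ne\eta\in T_yY_r$ with $\langle\eta,y\rangle=0$. Differentiating (2.1) gives
$$N\langle y,y'\rangle^{N-1}\langle\eta,y'\rangle=\sum\partial_\eta H_j(y)\,\overline{H_j(y')}\qquad(y'\in Y_r).$$
By irreducibility the left side is not identically zero, so $\partial_\eta H(y)\ne0$. Differentiating again, in $y'$ at $y$, we obtain
$$N\langle y,y\rangle^{N-1}\langle\eta,\eta\rangle=\|\partial_\eta H(y)\|^2>0.$$
This proves 3. ∎

The necessity of the weak Cauchy–Schwarz inequality is in [DV04]. The point of Theorem 2.1 is that the inequalities become strict, and sufficient, once they are read on $Y_r$ with its singular tangent spaces.

# Part 2. Numerical Conditions for Positivity

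## Chapter 3. The Perron–Frobenius eigenvalue on the toric cone

Fix $S$ as in the Introduction, and let $Y\subset\mathbb C^S$ be the closure of $\{(w^s)_{s\in S}\}$. Let $w_F$ be the point with coordinates $w^s$ for $s\in S_F$ and $0$ otherwise. We recall three standard facts [GKZ94, Chapters 5 and 6].

* The ideal of $Y$ is generated by the binomials expressing the additive relations in $S$.
* The nonzero points of $Y$ are the points $w_F$.
* The compact set $Y_1=\{y\in Y:y_s\ge0,\ \sum y_s=1\}$ is homeomorphic to $\Delta$.

We represent each $f\in\mathcal A_m$ by a real homogeneous polynomial on $\mathbb C^S$. With coordinatewise products, $f(y\bar y')$ is then a form of degree $m$. We call $f$ *strict* if this form is strict on $Y$.

**Lemma 3.1.** *If $f$ is strict and $q\in\mathcal A_j$ is positive on $Y_1$, then $qf^N$ is full for all large $N$.*

*Proof.* By Theorem 1.3, $(qf^N)(w\bar w')=\sum H_i(w)\overline{H_i(w')}$, where the $H_i$ span all polynomials supported in $(j+mN)S$. Compare the coefficients of $w^\gamma\bar w'^\gamma$. The coefficient of $qf^N$ at $\gamma$ is $\sum_i|H_{i,\gamma}|^2>0$. ∎

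**Lemma 3.2.** *Let $\eta\in T_yY$, where $y=w_F$. There are a linear functional $\ell:\mathbb Z^{d+1}\to\mathbb C$ and numbers $b_g$, indexed by the atoms of $\mathcal N_F$, such that*
$$\eta_s=\begin{cases}\ell(s)\,w^s&\text{if }s\in S_F,\\ b_g\,w^s&\text{if the class of }s\text{ is an atom }g,\\ 0&\text{otherwise.}\end{cases}$$

*Proof.* We differentiate the binomial relations at $y$. Those among the points of $S_F$ show that $s\mapsto\eta_s/w^s$ extends to a homomorphism on $\Gamma_F$, and hence on $\mathbb Z^{d+1}$.

Below, $\gamma$ and $\gamma'$ denote sums of points of $S_F$. If $s,s'\notin S_F$ have the same class, then $s+\gamma=s'+\gamma'$ for some $\gamma,\gamma'$. This gives $\eta_sw^\gamma=\eta_{s'}w^{\gamma'}$, that is, $\eta_s/w^s=\eta_{s'}/w^{s'}$.

If the class of $s$ is neither zero nor an atom, then some $s+\gamma$ is a sum of points of $S$, at least two of which lie outside $S_F$. The corresponding monomial vanishes to second order at $y$, so $\eta_s=0$. ∎

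Now let $J=\sum_{s\in S}J_sw^s$, where the $J_s$ are arbitrary real $n\times n$ matrices. Write $J(y)=\sum y_sJ_s$, so that $J_F(w)=J(w_F)$. Let $\rho$ denote spectral radius. We assume the following for every face $F$.

* (P1) For $u>0$, the matrix $J_F(u)$ has an algebraically simple eigenvalue $\lambda_F(u)>0$ which exceeds the modulus of every other eigenvalue.
* (P2) $\rho(J_F(w))<\lambda_F(|w|)$ if $w$ is not aligned on $F$.
* (P3) $\langle\alpha|J_g(u)v\rangle/\langle\alpha|v\rangle>0$ for every atom $g$ and all $u>0$. Here $\alpha$ and $v$ are the left and right eigenvectors of $J_F(u)$ for $\lambda_F(u)$.

For $n=1$ these hypotheses are condition 4 of Theorem A.

By (P1), the dominant eigenvalue $\lambda$ and its spectral projection $\Pi$ extend holomorphically to a neighborhood of $Y_1$ in $\mathbb C^S$, and by homogeneity to its positive multiples. Since $Y_1$ is contractible, we can choose real $\alpha$ and $v$ continuously on $Y_1$ with $\langle\alpha|v\rangle=1$. Then $\Pi=v\alpha$ and $\partial\lambda/\partial y_s=\langle\alpha|J_sv\rangle$.

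A row $a$ with entries in $\mathcal A_i$ is *positive* if $av>0$ on $Y_1$. A column $b$ with entries in $\mathcal A_j$ is *positive* if $\alpha b>0$ on $Y_1$.

**Theorem 3.3.** *Assume (P1)–(P3).*

1. *If $a$ is a positive row and $b$ is a positive column, then $aJ^Nb$ is full for all large $N$.*
2. *The function $x\mapsto\lambda_\Delta(x,1)$ is the Perron–Frobenius eigenvalue of a primitive matrix whose entries are Laurent polynomials with nonnegative coefficients.*

For $d=0$, part 2 corresponds, over the reals, to the results of Handelman [Han81] and Lind [Lin84]. We prove the theorem through a series of lemmas. The argument in the first one is of a type going back to Hayman's work on the maximum modulus.

**Lemma 3.4.** *Let $\theta$ be a real linear functional which is not constant on $S_F$, and put*
$$\varphi_\theta(\tau)=\log\lambda_F(ue^{\tau\theta}),\qquad\text{where }(ue^{\tau\theta})^s=u^se^{\tau\theta(s)}.$$
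*Then $\varphi_\theta''>0$ on $\mathbb R$.*

*Proof.* It suffices to consider $\tau=0$. By (P2), $\operatorname{Re}\varphi_\theta(\tau)<\varphi_\theta(\operatorname{Re}\tau)$ for small nonreal $\tau$. So $\varphi_\theta$ is not affine. Let $c\tau^k$ be its first nonzero Taylor term with $k\ge2$.

Letting $\tau\to0$ along the ray of argument $\vartheta$ gives $c\cos k\vartheta\le c\cos^k\vartheta$. The choice $\vartheta=\pi/k$ shows that $c>0$. The choice $\vartheta=2\pi/k$ then excludes $k\ge3$. ∎

If $\theta$ is constant on $S_F$, then $\varphi_\theta$ is affine.

**Lemma 3.5.** *Let $y\in Y\setminus\{0\}$, and write $|y|^2=y\bar y$.*

1. *$\rho(J(y\bar y'))^2<\lambda(|y|^2)\,\lambda(|y'|^2)$ for $y'\in Y\setminus\mathbb Cy$.*
2. *$\mathcal L_y(\eta):=\partial_\eta\bar\partial_\eta\log\lambda(|y|^2)>0$ for $\eta\in T_yY\setminus\mathbb Cy$.*

*Proof.* 1. Write $y=w_F$ and $y'=w'_{F'}$. If $F\cap F'=\varnothing$, then $J(y\bar y')=0$. Otherwise put $E=F\cap F'$. Then
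$$\rho(J_E(w\bar w'))^2\le\lambda_E(|w||w'|)^2\le\lambda_E(|w|^2)\,\lambda_E(|w'|^2)\le\lambda_F(|w|^2)\,\lambda_{F'}(|w'|^2).$$
The first step is (P2), and the second is Lemma 3.4.

For the third step, suppose $E\neq F$ and take $\theta=-\omega_E$. The function $\varphi_\theta$ is strictly convex and tends to $\log\lambda_E(u)$ at $+\infty$. So it is strictly decreasing, and $\lambda_E(u)<\lambda_F(u)$. The same applies to $F'$.

Equality throughout therefore requires $F=F'$. It also requires $w^s/w'^s$ to have constant modulus and constant argument on $S_F$. Then $y'\in\mathbb Cy$.

2. Put $u=|w|^2$, and write $\ell=\ell_1+i\ell_2$ in Lemma 3.2. The chain rule gives
$$\mathcal L_y(\eta)=\varphi_{\ell_1}''(0)+\varphi_{\ell_2}''(0)+\sum_{g\text{ atom}}|b_g|^2\,\frac{\langle\alpha|J_g(u)v\rangle}{\lambda_F(u)\,\langle\alpha|v\rangle}.$$
By Lemma 3.4 and (P3), this is positive unless all $b_g$ vanish and $\ell$ is constant on $S_F$. In that case $\eta\in\mathbb Cy$. ∎

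**Proposition 3.6.** *If $a$ and $b$ are positive, then $f_m=aJ^mb$ is strict for all large $m$.*

*Proof.* Separate the Perron part of $J$ from the rest. On a fixed complex neighborhood of $Y_1$ we have $J^m=\lambda^m(\Pi+O(\kappa^m))$ with $\kappa<1$. Since $a\Pi b>0$ on $Y_1$, on a smaller neighborhood and for large $m$ we have
$$\log f_m=m\log\lambda+\psi_m.\tag{3.1}$$
Here the $\psi_m$ are holomorphic, real at real points, and uniformly bounded together with their first two derivatives. This gives (S1).

The pairs of unit vectors $(y,\eta)$ with $y\in Y$, $\eta\in T_yY$ and $\eta\perp y$ form a compact set. On it, $\mathcal L_y(\eta)$ has a positive minimum by Lemma 3.5. By (3.1), (S3) holds for large $m$.

Suppose (S2) fails for infinitely many $m$, at independent unit vectors $y_m,y'_m\in Y$. Pass to a subsequence with $y_m\to y$ and $y'_m\to y'$.

*Case 1: $y$ and $y'$ are independent.* Choose $\rho_0$ with
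$$\rho(J(y\bar y'))<\rho_0<\sqrt{\lambda(|y|^2)\lambda(|y'|^2)}.$$
Cauchy's formula gives $\|J^m\|\le C\rho_0^m$ uniformly near $y\bar y'$. Together with (3.1), this gives (S2) at $(y_m,y_m')$ for large $m$, a contradiction.

*Case 2: $y$ and $y'$ are dependent.* Rescale $y'_m$ so that $y'_m=y_m+\epsilon_m\eta_m$, where $\eta_m\perp y_m$ is a unit vector and $0<\epsilon_m\to0$. We may assume $\eta_m\to\eta$. Taking difference quotients of polynomials vanishing on $Y$ shows that $\eta\in T_yY$.

Put $\Psi(y,y')=\log f_m(y\bar y')$. The difference
$$\Psi(y_m,y_m)+\Psi(y'_m,y'_m)-\Psi(y_m,y'_m)-\Psi(y'_m,y_m)$$
is $\epsilon_m^2$ times an average of the mixed second derivative of $\Psi$ in the direction $\eta_m$. By (3.1) it equals
$$\epsilon_m^2\bigl(m(\mathcal L_y(\eta)+o(1))+O(1)\bigr),$$
which is positive for large $m$. This positivity is exactly (S2), again a contradiction. ∎

## Chapter 4. The dimension group of $J$

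The entries of $J^m$ need not be positive on $Y_1$, because $\alpha$ and $v$ may have coordinates of both signs. We remove this difficulty by showing that the order of a dimension group attached to $J$ is determined by the eigenvectors. The use of pure states for such purposes follows Goodearl and Handelman; see [Goo86]. For $n=1$ the next proposition is trivial, with $W=L=J$.

**Proposition 4.1.** *Assume (P1). For some $k$ there is a factorization $J^{2k}=WL$ into rectangular matrices over $\mathcal A_k$, where the columns of $W$ and the rows of $L$ are positive.*

*Proof.* Let $G$ be the inductive limit of
$$M_n(\mathcal A_0)\longrightarrow M_n(\mathcal A_2)\longrightarrow M_n(\mathcal A_4)\longrightarrow\cdots,\qquad X\longmapsto JXJ.$$
Write $[X]$ for the class of $X$. Let $G_+$ be the convex cone generated by the classes $[ba]$, where $b$ is a positive column and $a$ is a positive row of the same degree. It suffices to prove that the class $[I]$ of the identity matrix lies in $G_+$.

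*An order unit.* By the Stone–Weierstrass theorem, $\bigcup_j\mathcal A_j$ is dense in $C(Y_1)$. So there are positive $b_0$ and $a_0$ of a common degree $D$. We use the identity
$$(b_1+b)(a_1-a)+(b_1-b)(a_1+a)=2b_1a_1-2ba.\tag{4.1}$$
Given any $b,a$ of degree $j\ge D$, take $b_1=CJ^{j-D}b_0$ and $a_1=Ca_0J^{j-D}$ with $C$ large. Then (4.1) shows that $C^2[b_0a_0]-[ba]\in G_+$. The classes $[ba]$ span $G$, so $[b_0a_0]$ is an order unit.

By the Hahn–Banach and Krein–Milman theorems, an element of $G$ on which every pure state is strictly positive lies in $G_+$. So let $\Lambda$ be a pure state.

*The state lives at one point.* For $f\in\mathcal A_{2j}$, define $\Theta_f[X]=[fX]$. Choose $C$ with $C\lambda>1$ on $Y_1$. If $b$ and $a$ are positive, then so are $CJb\pm y_sb$ and $CaJ\pm y_{s'}a$. By (4.1), the operators $C^2\pm\Theta_{y_sy_{s'}}$ preserve $G_+$. Purity now implies that $\Lambda\circ\Theta_{y_sy_{s'}}$ is a multiple of $\Lambda$. Hence
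$$\Lambda\circ\Theta_f=\chi(f)\Lambda$$
for a character $\chi$ of the algebra $\bigoplus_j\mathcal A_{2j}$.

The column $(y_s+\epsilon\sum_ty_t)b$ is positive for $\epsilon>0$, and similarly for rows. Letting $\epsilon\to0$ shows that $\chi$ is nonnegative on monomials. So $\chi$ is evaluation at the point $y\in Y$ with $y_s=\chi(w^{2s})^{1/2}\ge0$. Therefore
$$\Lambda[X]=\operatorname{tr}(BX(y))$$
for a fixed real matrix $B$. Since $\Lambda\ne0$ and $[X]=[JXJ]$, we have $B\ne0$ and $y\ne0$.

*The state is given by the eigenvectors.* We have $a(y)Bb(y)\ge0$ for all positive $a$ and $b$. By Stone–Weierstrass again, the values $b(y)$ are dense in the half-space $\{\xi:\alpha\xi>0\}$, and the values $a(y)$ are dense in $\{\xi:\xi v>0\}$. Here $\alpha$ and $v$ are taken at $y/\sum y_s$. This forces $B=c\,v\alpha$ with $c>0$. Thus
$$\Lambda[I]=c\,\langle\alpha|v\rangle>0.\qquad∎$$

*Proof of Theorem 3.3.* Take $W$ and $L$ from Proposition 4.1. By Proposition 3.6 there is an $m$ such that, for all $m'\ge m$, the entries of $LJ^{m'}W$, $aJ^{m'}W$ and $LJ^{m'}b$ are strict. Put $T=LJ^mW$.

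Every large $N$ can be written as $N=t(2k+m)+2k+2m+i$ with $0\le i<2k+m$. Then
$$aJ^Nb=(aJ^{m+i}W)\,T^t\,(LJ^mb).$$
The right side is a sum of products $q\prod T_{\mu\nu}^{\,n_{\mu\nu}}$. Here $\sum n_{\mu\nu}=t$, and $q$ belongs to a fixed finite set of polynomials positive on $Y_1$.

By Lemma 3.1, choose $N_0$ such that every $T_{\mu\nu}^{N_0}$ is full. When $t$ is large, one of the exponents in each product is large. Reduce the other exponents modulo $N_0$, which splits off full factors. What remains is a large power of one strict polynomial times a positive polynomial from a fixed finite set. It is full by Lemma 3.1. Products of full polynomials are full, and so are sums of full polynomials of equal degree. This proves 1.

For 2, part 1 shows that $B_N=LJ^NW$ has full entries for large $N$. The row $\alpha W$ has positive entries and satisfies $\alpha WB_N=\lambda^e\alpha W$, where $e=N+2k$. Form the block matrix (0.1) with
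$$m_e=\tfrac12B_N(x,1),\qquad m_{e+1}=\tfrac12B_{N+1}(x,1),$$
and all other $m_j$ zero. It is irreducible and has cycles of lengths $e$ and $e+1$, so it is primitive. It has the positive left eigenvector $(\alpha W,\lambda^{-1}\alpha W,\dots,\lambda^{-e}\alpha W)$ with eigenvalue $\lambda$. ∎

## Chapter 5. Complete solution for polynomials

*Proof of Theorem A.* The implication 4 ⇒ 2 is Theorem 3.3 with $n=1$ and $a=b=1$, and 2 ⇒ 1 is clear.

Assume 1. Then $p$ has no zero in the positive orthant, and so is positive there. Taking $m_N=p^N$ and all other $m_j$ zero gives 3.

It remains to prove 3 ⇒ 4. Put $T=\sum m_j(x)z^j$, which is nonzero. For $x>0$ we have $p(x)>0$ and $T(x,1/p(x))=1$. Hence $p^n=\sum m_jp^{n-j}$ identically, and we obtain the factorization
$$1-T=(1-P)\,h,\qquad h=\sum_{j=0}^{n-1}\bigl(p^j-m_1p^{j-1}-\dots-m_j\bigr)z^j.\tag{5.1}$$
The coefficients of $h$ are the coordinates of the right eigenvector $v$ of (0.1), and $\alpha=(1,p^{-1},\dots,p^{1-n})$. So on $\{P=1\}$ the cofactor $h$ is the pairing $\langle\alpha|v\rangle$ of [BJO04].

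Since $0\le m_j\le p^j$ on the positive orthant, the support of $m_jz^j$ lies in $j\Delta$. Thus $T$ and $h$ are supported in the cone over $\Delta$. Fix a face $F$, and let $T^F$ and $h^F$ consist of the terms supported in the cone over $F$.

*Step 1: the factorization on $F$.* Multiply each monomial $w^\gamma$ by $\epsilon^{\omega_F(\gamma)}$ and let $\epsilon\to0$. This gives
$$1-T^F=(1-P_F)\,h^F.\tag{5.2}$$
In particular $T^F\ne0$. The positive root in $z$ of the rescaled equation $T=1$ converges to that of $T^F=1$. It follows that $P_F>0$ on the positive orthant, and that $P_F(u)=1$ if and only if $T^F(u)=1$. Applying $z\,\partial/\partial z$ to (5.2) gives
$$h^F(u)=z\,\frac{\partial T^F}{\partial z}(u)>0\qquad\text{when }u>0\text{ and }P_F(u)=1.\tag{5.3}$$

*Step 2: condition (b).* Suppose $|P_F(w)|\ge P_F(|w|)$. Multiplying $z$ by a complex number, we may assume $P_F(w)=1$. Then $P_F(|w|)\le1$, so $T^F(|w|)\le1$. But $T^F(w)=1$ by (5.2). Since $T^F$ has nonnegative coefficients, we conclude that $P_F(|w|)=1$ and that every monomial of $T^F$ is positive at $w$.

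Put $\zeta=w/|w|$. Then $T^F(\zeta\,\cdot)=T^F$, so $1-P_F(\zeta\,\cdot)$ divides $1-T^F$. This polynomial is irreducible, being of degree one in $z$ with constant term $1$. It vanishes at $|w|$, so by (5.3) it does not divide $h^F$. Hence it equals $1-P_F$. Thus $\zeta^s=1$ for $s\in S_F$, and $w$ is aligned on $F$.

*Step 3: $T^F$ is supported in $\Gamma_F$.* Let $\zeta$ be a point of the compact torus with $\zeta^\gamma=1$ for all $\gamma\in\Gamma_F$. Choose $u>0$ with $P_F(u)=1$. Step 2, applied to $w=\zeta u$, shows that $\zeta^\gamma=1$ on the support of $T^F$. The assertion follows by duality. By (5.1), $h^F$ is also supported in $\Gamma_F$.

*Step 4: condition (a).* Let $\mathcal N'\subset\mathbb Z^{d+1}/\Gamma_F$ be the monoid generated by the classes of the exponents of $P$ and $T$. By Step 3, $\omega_F>0$ on $\mathcal N'\setminus\{0\}$, so $\mathcal N'$ is generated by its atoms. By (5.1), it contains the classes of all exponents of $h$.

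Let $g$ be an atom of $\mathcal N'$. The terms of class $g$ in (5.1) give
$$T_g=P_g\,h^F-(1-P_F)\,h_g.$$
Therefore
$$T_g(u)=P_g(u)\,h^F(u)\qquad\text{when }u>0\text{ and }P_F(u)=1.$$

If $T_g=0$, then (5.3) and homogeneity in $z$ give $P_g=0$. This is impossible, because an atom must be the class of an exponent of $P$ or of $T$. So $T_g(u)>0$, and (5.3) and homogeneity give $P_g>0$ on the whole positive orthant.

In particular every atom of $\mathcal N'$ belongs to $\mathcal N_F$. Hence $\mathcal N'=\mathcal N_F$, and (a) is proved. ∎

## Chapter 6. Further comments and an example

**Corollary 6.1.** *For polynomials with algebraic coefficients, each of the following properties is decidable.*

1. *All large powers of a real Laurent polynomial have nonnegative coefficients.*
2. *All large powers of a Hermitian polynomial are squared norms.*
3. *All large powers of a real symmetric polynomial in $n$ variables are Schur positive.*

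*Proof.* The faces and atoms in Theorem A can be listed, and the ideal of $Y_r$ in Theorem 2.1 can be computed by elimination. The remaining conditions are first-order statements over the real algebraic numbers, so Tarski's theorem decides them. This proves 1 and 2.

For 3, given a symmetric polynomial $f$ and an $n\times n$ complex matrix $Z$, let $r(Z)$ be the value of $f$ at the eigenvalues of $ZZ^*$. A Schur polynomial gives $\sum_{i,j}|\pi(Z)_{ij}|^2$, where $\pi$ is the corresponding irreducible representation in an orthonormal basis. These matrix coefficients are linearly independent. So $f^N$ is Schur positive if and only if $r^N$ is a squared norm, and 2 applies. ∎

**Example 6.2.** For $c>0$, let
$$p=(1+x_1)^2(1+x_2^2+x_2^5)+x_2^3(1-cx_1+x_1^2).$$
No power of $p$ contains the monomial $x_2$, so the criterion of [TT19] does not decide this family. We claim that the large powers of $p$ have nonnegative coefficients if and only if $c<2$.

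On each horizontal edge of the Newton polygon, the atoms contribute $x_2^2(1+x_1)^2$ and $x_2^3(1-cx_1+x_1^2)$. Thus $c<2$ is necessary.

Conversely, let $c<2$, and note that $1+t^2+t^5\ge2t^3$ for $t>0$. On each vertical edge the single atom contributes $x_1(2+2x_2^2+2x_2^5-cx_2^3)$, which is positive. The term $x_1x_2^3$ is not an atom at any vertex. All edge polynomials have nonnegative coefficients, and $p>0$ on the positive quadrant. So only (b) for the whole polygon remains.

If $x_1>0$, then (b) is clear. Otherwise write $x_1=\varrho e^{i\vartheta}$, and put $\sigma=\varrho+\varrho^{-1}\ge2$ and $\tau=1-\cos\vartheta>0$. Then
$$(1+\varrho)^2-|1+x_1|^2=2\varrho\tau,$$
$$|x_1+x_1^{-1}-c|^2=(\sigma-c)^2+2\sigma c\tau-4\tau(2-\tau)<(\sigma-c+4\tau)^2.$$
The last inequality holds because $(2c-8)\sigma+8c-8\le12c-24<0$. Combining these with $1+t^2+t^5\geq2t^3$ at $t=|x_2|$ gives $|p(x)|<p(|x|)$.

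**Remark 6.3.** Theorems A and 2.1 are complete characterizations, but we give no explicit bound for the first good exponent. Theorem 3.3(2) is only a sufficient condition, with real coefficients. It does not characterize all Perron–Frobenius eigenvalues of nonnegative polynomial matrices, since (P1) may fail on a face.
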